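\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\fl}{\operatorname{f.l.}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\dimv}{\underline{\dim}\,}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\renewcommand{\P}{\mathcal P}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
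\newtheorem{definition}[lemma]{Definition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title{Attractor bricks over Jacobian algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the attractor conjecture for all toric Calabi-Yau threefolds and all local del Pezzo surfaces. Over the Jacobian algebra of a consistent dimer model or of a geometric helix, a brick which is semistable for its own attractor parameter is either simple or has its class in the radical of the Euler form. Hence all Donaldson-Thomas invariants outside the radical are determined by the quiver.

This property is preserved by mutation of quivers with potentials. For three-dimensional non-commutative crepant resolutions in general, and for 2-CY-tilted algebras, we bound the dimension vectors of the possible exceptions.
\end{abstract}

\maketitle
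\tableofcontents

\section*{Introduction}

Mutation of quivers with potentials (QP's) was introduced in \cite{dwz} as an extension of the classical reflection functors. Buan, Iyama, Reiten and Smith \cite{birs} matched it with mutation of cluster-tilting objects and of tilting modules over 3-Calabi-Yau (3-CY) algebras. They showed that it changes the category of finite length modules only at one simple module, and that a cluster-tilted algebra can be recovered from its quiver. For 3-CY algebras the last statement fails, since the potentials have moduli. One can still ask how much of the module theory is dictated by the quiver.

Wall-crossing makes this question precise. Let $\chi$ be the antisymmetric Euler form. The Donaldson-Thomas (DT) invariants of a QP count semistable modules, and they are all determined by $\chi$ and the \emph{attractor invariants} $\Omega_*(d)$ \cite{ks,ab,moz}. The latter count modules of dimension vector $d$ which are semistable for a small perturbation of $\chi(-,d)$. We call $d$ \emph{central} if $\chi(-,d)=0$. Central dimension vectors take no part in wall-crossing. The \emph{attractor conjecture} says that for non-central $d$ we have $\Omega_*(d)=0$, unless $d$ is the class of a simple module. It was formulated by Beaujard, Manschot and Pioline \cite{bmp} for the QP's of helices on del Pezzo surfaces, and by Mozgovoy and Pioline \cite{mp} for the QP's of consistent dimer models, which describe toric Calabi-Yau threefolds.

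We prove the conjecture by showing that the modules to be counted do not exist. Call a module $N$ of finite length an \emph{attractor brick} if $\End(N)=\CC$ and $\chi(L,N)\le0$ for every submodule $L$ of $N$. Our results are the following. Further definitions are in section \ref{s:prelim}.

(A) Over a 2-CY-tilted algebra, every attractor brick is a subquotient of an indecomposable projective module (Theorem \ref{t:2cy}).

(B) Let $\Lambda=\End_R(M_1\oplus\cdots\oplus M_n)$ be a non-commutative crepant resolution of a three-dimensional Gorenstein singularity, and let $\delta=(\rk M_i)_i$. Every non-central attractor brick has dimension vector smaller than $\delta$ (Theorem \ref{t:bound}). In particular only finitely many dimension vectors occur.

(C) If all $M_i$ have rank one, as for a consistent dimer model, then every non-central attractor brick is simple (Theorem \ref{t:toric}). The same holds for all QP's obtained from a consistent dimer model by mutation (Corollary \ref{c:mutation}), and for every geometric helix on every del Pezzo surface (Theorem \ref{t:helix}).

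(D) The attractor conjecture holds for all consistent dimer models and all geometric helices, and their non-central DT invariants are determined by the quiver. For helices the attractor invariants also vanish on all central dimension vectors which are not multiples of $\delta$ (Theorem \ref{t:dt}). We do not compute the central attractor invariants of dimer models.

The proof of (B) has two steps. A module $N$ defines an exceptional divisor on each crepant resolution. We take the resolution given by the attractor parameter of $N$ itself, and the negativity lemma then forces this divisor to be effective and to cover the whole exceptional fibre. It follows that $N$ has non-zero maps to or from every module parametrized by that fibre. We then use elementary modifications along an arc to turn one of these maps into an embedding.

The question of when only simple modules are stable for their own attractor parameter was raised by Bridgeland \cite{br}, who calls such QP's genteel. For non-degenerate QP's with a green-to-red sequence the attractor invariants were determined by Mou \cite{mou} and Qin \cite{qin}, and their behaviour under mutation is studied in \cite{mou}. The attractor conjecture was proved for local $\mathbb P^2$ by Bousseau, Descombes, Le Floch and Pioline \cite{bdlp}, and local $\mathbb P^1\times\mathbb P^1$ is treated in \cite{lpr}. To our knowledge it was previously known only for individual threefolds of this kind, with computational evidence for many others in \cite{bmp,mp}. Our modifications are modelled on those of Langton \cite{la}. The use of $\Hom$-vanishing against point modules comes from \cite{bkr,ci,br2}, and the plane configuration in section \ref{s:helix} goes back to Hille and Perling \cite{hp}.

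Section \ref{s:prelim} contains background material. In section \ref{s:2cy} we prove (A), which shows the modification argument in its simplest form. Sections \ref{s:lattice} and \ref{s:3cy} prove (B). Dimer models and mutation are treated in section \ref{s:dimer}, helices in section \ref{s:helix}, and DT invariants in section \ref{s:dt}.

\medskip\noindent{\bf Conventions }
We work over $\CC$, with left modules and the usual composition of maps. We write $(-)^*$ for the $\CC$-dual, and $\hom$ and $\ext^k$ for the dimensions of $\Hom$ and $\Ext^k$. Vectors in $\ZZ^n$ are ordered componentwise, $d<d'$ means $d\le d'$ and $d\neq d'$, and $\varepsilon_1,\dots,\varepsilon_n$ are the unit vectors.

\section{Preliminaries on stability and 3-CY algebras}\label{s:prelim}

This section fixes the setting and states the known results on which we rely.

\subsection{Attractor bricks}
Let $\Lambda$ be a 2-CY-tilted algebra, a Jacobian algebra $\P(Q,W)$, or an algebra as in section \ref{ss:nccr}. Let $\fl\Lambda$ be its category of finite length modules (in the last case, those supported at a fixed point), with simple objects $S_1,\dots,S_n$. For $L,N\in\fl\Lambda$ put
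\begin{equation}\label{e:chi}
\chi(L,N)=\hom(L,N)-\ext^1(L,N)+\ext^1(N,L)-\hom(N,L).
\end{equation}
This number depends only on $\dimv L$ and $\dimv N$, by \cite{pa}, \cite{ky} and \cite{ir} respectively. So $\chi$ is an antisymmetric bilinear form on $\ZZ^n$. Up to sign, its matrix is the exchange matrix of the quiver.

Let $\theta$ be a linear form on $\RR^n$. A module $N$ is \emph{$\theta$-semistable} if $\theta(N)=0$ and $\theta(L)\le0$ for all submodules $L$. It is \emph{$\theta$-stable} if moreover $N\neq0$ and $\theta(L)<0$ for $0\neq L\neq N$. The $\theta$-semistable modules form an abelian subcategory $\W_\theta$ closed under extensions, and its simple objects are the $\theta$-stable modules. We call the composition factors in $\W_\theta$ \emph{stable factors}. A submodule or factor module $L$ of an object of $\W_\theta$ lies in $\W_\theta$ if and only if $\theta(L)=0$.

\begin{definition}
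For $N\in\fl\Lambda$ put $\theta_N=\chi(-,N)$. We call $N$ \emph{central} if $\theta_N=0$. We call $N$ an \emph{attractor brick} if $\End(N)=\CC$ and $N$ is $\theta_N$-semistable.
\end{definition}

Simple modules are attractor bricks. Over the path algebra of an acyclic quiver there are no others, since a sink $k$ of the support of a non-simple brick $N$ gives a submodule $S_k$ with $\chi(S_k,N)>0$.

\subsection{Non-commutative crepant resolutions}\label{ss:nccr}
In sections \ref{s:lattice} and \ref{s:3cy} we assume the following.
\begin{itemize}
\item[(N1)] $R$ is a finitely generated normal Gorenstein $\CC$-domain of dimension three.
\item[(N2)] $M=M_1\oplus\cdots\oplus M_n$ is a reflexive $R$-module, and $\Lambda=\End_R(M)$ has finite global dimension and is maximal Cohen-Macaulay over $R$. We write $e_i\in\Lambda$ for the projection onto $M_i$.
\item[(N3)] $\m$ is a maximal ideal of $R$, and the simple $\Lambda$-modules annihilated by $\m$ are one-dimensional modules $S_1,\dots,S_n$ with $e_iS_i=S_i$.
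\end{itemize}
Here $\fl\Lambda$ consists of the finite dimensional modules annihilated by a power of $\m$. We put $\dimv N=(\dim e_iN)_i$ for any finite dimensional module $N$, and $r_i=\rk M_i$ and $\delta=(r_i)_i$.

The algebra $\Lambda$ has global dimension three and is 3-CY \cite{ir}. For $L,N\in\fl\Lambda$ and any $\Lambda$-module $B$ we have
\begin{equation}\label{e:cy}
\Ext^k(L,N)\simeq\Ext^{3-k}(N,L)^*,\qquad \Ext^3(N,B)\simeq N^*\otimes_\Lambda B.
\end{equation}
Thus $\chi(L,N)=\sum_k(-1)^k\ext^k(L,N)$. By (N3), the finitely generated projective $\Lambda_\m$-modules are direct sums of the $\Lambda_\m e_i$. Comparing ranks in a projective resolution of $M_\m$ shows that $\delta$ is indivisible.

\begin{definition}
A \emph{model} of $\Lambda$ consists of a smooth variety $X$, a projective birational morphism $\pi\colon X\to\Spec R$, and a $\Lambda\otimes_R\OO_X$-module $\T$, such that each $\T_i=e_i\T$ is a vector bundle of rank $r_i$ and
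\[\Psi=R\Gamma(X,\T\otimes-)\colon D^{\rm b}(\operatorname{coh}X)\to D^{\rm b}(\operatorname{mod}\Lambda)\]
is an equivalence.
\end{definition}

A quasi-inverse of $\Psi$ is $\Phi=\T^\vee\otimes^L_\Lambda-$. It takes $\fl\Lambda$ to complexes supported on the closed set $F=\pi^{-1}(\m)$. The fibres $G_x=\Psi(\OO_x)$ of $\T$ are the \emph{point modules}. They have dimension vector $\delta$. For an integral linear form $\theta$ with $\theta(\delta)=0$ we put
\[\ell(\theta)=-\sum_i\theta(\varepsilon_i)\,c_1(\T_i).\]
A rational linear form $\theta$ with $\theta(\delta)=0$ is \emph{$\delta$-generic} if $\theta(d)\neq0$ for $0<d<\delta$. Such forms are dense among those vanishing on $\delta$.

\begin{proposition}\label{p:model}
\begin{itemize}
\item[(a)] \cite[Theorem 6.3.1]{vdb} For each $\delta$-generic $\theta$ there is a model whose point modules are all $\theta$-stable.
\item[(b)] \cite{ki} Let $\theta$ be integral, and assume that all point modules of a model are $\theta$-semistable. Then $\ell(\theta)\cdot C\ge0$ for every irreducible curve $C\subset F$. If $\ell(\theta)\cdot C>0$, then infinitely many non-isomorphic modules occur as stable factors of the $G_x$ with $x\in C$.
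\end{itemize}
\end{proposition}

Part (b) holds because the points of King's moduli space parametrize semistable modules up to having the same stable factors, and an ample class on that space pulls back to a positive multiple of $\ell(\theta)$.

\section{Attractor bricks over 2-CY-tilted algebras}\label{s:2cy}

In the finite dimensional case the bound follows directly from \eqref{e:chi}.

\begin{theorem}\label{t:2cy}
Let $\Lambda$ be a 2-CY-tilted algebra and $N$ an attractor brick. Then $N$ is a subquotient of every indecomposable projective module $P$ with $\Hom(P,N)\neq0$.
\end{theorem}

\begin{proof}
Call a submodule $B\subset P$ \emph{good} if $\chi(P/B,N)\le0$. Then $P$ is good. If $B$ is good, then so is the kernel of any $f\colon B\to N$, since $\chi(\Im f,N)\le0$. Hence a minimal good submodule has no non-zero map to $N$. Choose $B$ maximal among the good submodules with $\Hom(B,N)=0$.

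Applying $\Hom(-,N)$ to $0\to B\to P\to P/B\to0$ gives $\Hom(P/B,N)\simeq\Hom(P,N)$ and $\Ext^1(P/B,N)=0$. Hence
\[0\ge\chi(P/B,N)\ge\hom(P,N)-\hom(N,P/B),\]
so there is a non-zero map $g\colon N\to P/B$. Write $\Im g=B'/B$. We have $\chi(\Im g,N)=-\chi(\Ker g,N)\ge0$, so $B'$ is good. By maximality there is a non-zero map $B'\to N$, and it vanishes on $B$. The composition $N\to B'/B\to N$ is non-zero, hence invertible. Thus $N\simeq B'/B$.
\end{proof}

\section{Lattices and divisors}\label{s:lattice}

Over a 3-CY algebra the submodules of $P$ will be replaced by lattices along an arc. In this section we set up this substitute. Fix a model $(X,\T)$ and put $\OO=\CC[[t]]$.

An \emph{arc} through $x\in F$ is a morphism $\gamma\colon\Spec\OO\to X$ which sends the closed point to $x$, and whose generic point lies over the open subset of $\Spec R\setminus\{\m\}$ where $M$ is locally free. There is an arc through every point of $F$. Given an arc, put
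\[A=\gamma^*\T,\qquad V=A[t^{-1}],\]
so that $A/tA=G_x$. A \emph{lattice} is a finitely generated $\OO$-submodule of $V$ which spans $V$ over $\CC((t))$ and is stable under $\Lambda$. If $B'\subset B$ are lattices, then $B/B'\in\fl\Lambda$.

For $N\in\fl\Lambda$, let $P_\bullet$ be a minimal projective resolution of $N$ over $\Lambda_\m$. For a lattice $B$, the complex $\Hom_\Lambda(P_\bullet,B)$ consists of finitely generated free $\OO$-modules. Some element of $\m$ acts invertibly on $V$, so the cohomology of this complex is torsion. Hence $\chi(N,B)=\sum_k(-1)^k\ext^k(N,B)$ is defined, and
\begin{equation}\label{e:add}
\chi(N,B)-\chi(N,B')=\chi(N,B/B')=-\theta_N(B/B')\qquad\text{for }B'\subset B.
\end{equation}

\begin{lemma}\label{l:lattice}
\begin{itemize}
\item[(a)] There is $c\ge0$ such that, for all $a\in\ZZ$, a lattice not contained in $t^{a+1}A$ contains $t^{a+c}A$.
\item[(b)] Let $B$ be a lattice with $\Hom(N,B/tB)=0=\Hom(B/tB,N)$. Then $\chi(N,B)\ge0$. If equality holds, then $\Ext^k(N,B/tB)=0$ for all $k$.
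\end{itemize}
\end{lemma}

\begin{proof}
(a) The algebra $\Lambda\otimes_R\CC((t))$ is a matrix algebra of size $\rk M=\dim V$, so it equals $\End_{\CC((t))}(V)$. Hence the image of $\Lambda\otimes_R\OO$ contains $t^c\End_\OO(A)$ for some $c$. This $c$ has the required property.

(b) The complex $\Hom_\Lambda(P_\bullet,B)$ is homotopy equivalent to a minimal complex of free $\OO$-modules, whose term in degree $k$ has rank $\ext^k(N,B/tB)$. By the assumption and \eqref{e:cy}, the minimal complex is concentrated in degrees $1$ and $2$. Its cohomology in degree $1$ is both free and torsion, so it vanishes. Thus $\chi(N,B)=\ext^2(N,B)\ge0$. If this number is zero, then the minimal complex is acyclic, hence zero.
\end{proof}

The numbers $\chi(N,A)$ for the different arcs are governed by a single divisor. The complex $\mathcal H_N=\Hom_\Lambda(P_\bullet,\T)$ is a complex of vector bundles on $X\times_{\Spec R}\Spec R_\m$. It is dual to $\Phi N$ and exact outside $F$. Put
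\[\Delta_N=-\sum_E\ \sum_k(-1)^k\operatorname{length}_{\OO_{X,E}}\bigl(H^k(\mathcal H_N)_E\bigr)\cdot E,\]
where $E$ runs through the prime divisors contained in $F$. This divisor depends only on $\dimv N$, and it depends on it additively.

\begin{lemma}\label{l:divisor}
\begin{itemize}
\item[(a)] For every arc $\gamma$ we have $\chi(N,\gamma^*\T)=-\ord_\gamma\Delta_N$.
\item[(b)] We have $\theta_N(\delta)=0$, and $\ell(\theta_N)\cdot C=-\Delta_N\cdot C$ for every curve $C\subset F$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Chapter II]{knm}, the determinant of a generically exact bounded complex of vector bundles has a canonical rational section. Its divisor is given by the alternating sum of the lengths of the cohomology, and it is compatible with every pullback which remains generically exact. For $\mathcal H_N$ this divisor is $-\Delta_N$. Pulling back along $\gamma$ gives (a).

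The alternating sum of the multiplicities of $\Lambda_\m e_i$ in $P_\bullet$ is $\chi(N,S_i)=-\theta_N(\varepsilon_i)$. So the class of $\mathcal H_N$ is $-\sum_i\theta_N(\varepsilon_i)[\T_i]$. Taking ranks and first Chern classes gives (b).
\end{proof}

In particular $\delta$ is central. The map $\theta\mapsto\ell(\theta)$ is usually not injective, but we have the following.

\begin{lemma}\label{l:trivial}
Let $\theta$ be integral with $\theta(\delta)=0$, and assume that $G_x$ is $\theta$-semistable for all $x\in F$. If $\ell(\theta)\cdot C=0$ for all curves $C\subset F$, then $\theta=0$.
\end{lemma}

\begin{proof}
For a coherent sheaf $\G$ supported on $F$, put
\[\theta(\G)=\sum_i\theta(\varepsilon_i)\,\chi(X,\T_i\otimes\G).\]
This is the value of $\theta$ on the class of $\Psi\G$. Each $\Phi S_i$ is supported on $F$, so it suffices to show that $\theta(\G)$ always vanishes.

It vanishes for $\G=\OO_x$. For an integral curve $C$, Riemann-Roch gives $\theta(\OO_C)=-\ell(\theta)\cdot C=0$. By d\'evissage it vanishes on all sheaves of dimension at most one. It remains to treat $\OO_E$ for a prime divisor $E\subset F$, and we know that $\theta$ takes the same value on all line bundles on $E$.

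Let $\mathcal L$ be a sufficiently ample line bundle on $E$. Then $\Psi\mathcal L=H^0(E,\T\otimes\mathcal L)$, and evaluation at finitely many points embeds this module in a direct sum of point modules. Hence $\theta(\mathcal L)\le0$. The surface $E$ is Gorenstein, and Serre duality gives
\[\Psi(\omega_E\otimes\mathcal L^{-1})=H^0(E,\T^\vee\otimes\mathcal L)^*[-2].\]
The module on the right is a factor module of a direct sum of point modules. Hence $\theta(\omega_E\otimes\mathcal L^{-1})\ge0$. Thus $\theta(\OO_E)=0$.
\end{proof}

We now choose the model according to $N$. Call a model \emph{adapted to $N$} if all its point modules are $\theta_N$-semistable. Adapted models exist: apply Proposition \ref{p:model}(a) to a $\delta$-generic form close to $\theta_N$.

\begin{proposition}\label{p:negativity}
Let $N\in\fl\Lambda$ be non-central, and let $(X,\T)$ be adapted to $N$.
\begin{itemize}
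\item[(a)] There is an irreducible curve $C\subset F$ with $\ell(\theta_N)\cdot C>0$.
\item[(b)] We have $\chi(N,\gamma^*\T)<0$ for every arc $\gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from Proposition \ref{p:model}(b) and Lemma \ref{l:trivial}.

The divisor $\Delta_N$ is supported on $F$. By Lemma \ref{l:divisor}(b) and Proposition \ref{p:model}(b), $-\Delta_N$ is $\pi$-nef, and it is non-zero by (a). The negativity lemma \cite[Lemma 3.39]{kom} says that a $\pi$-exceptional divisor whose negative is $\pi$-nef is effective, and that each fibre of $\pi$ is either contained in its support or disjoint from it. So $\Delta_N$ is effective with support $F$. Now (b) follows from Lemma \ref{l:divisor}(a).
\end{proof}

\section{Attractor bricks over 3-CY algebras}\label{s:3cy}

We can now carry over the argument of section \ref{s:2cy}. The additional difficulty is that chains of lattices need not terminate.

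\begin{theorem}\label{t:bound}
Let $\Lambda$ satisfy {\rm(N1)--(N3)}, and let $N$ be a non-central attractor brick. Then $N$ is a proper submodule of a module of dimension vector $\delta$. In particular $\dimv N<\delta$.
\end{theorem}

\begin{proof}
Put $\theta=\theta_N$ and fix a model adapted to $N$. Let $\mathcal S$ be the Serre subcategory of $\W_\theta$ generated by $N$. It has only finitely many simple objects. By Propositions \ref{p:negativity}(a) and \ref{p:model}(b) there is $x\in F$ with $G_x\notin\mathcal S$. Choose an arc through $x$, and let $c$ be as in Lemma \ref{l:lattice}(a). All the modules $t^aA/t^bA$ with $a\le b$ are iterated extensions of $G_x$, so they lie in $\W_\theta$.

(i) We first find a lattice $A_0\subset A$ with $A/A_0\in\mathcal S$ and $\Hom(A_0/tA_0,N)=0$.

Consider the lattices $B\subset A$ with $A/B\in\mathcal S$. None of them is contained in $tA$, since $A/tA\in\W_\theta\setminus\mathcal S$. So they all contain $t^cA$, and there is a minimal one $A_0$. Let $f\colon A_0/tA_0\to N$ be a homomorphism, and let $B\subset A_0$ be the preimage of its kernel. It is a lattice, because it is a $\Lambda$-submodule between $tA_0$ and $A_0$. We have $\theta(A/B)=\theta(\Im f)\le0$. On the other hand $A/B$ is a factor module of $A/t^{c+1}A$, so $\theta(A/B)\ge0$. Hence $\theta(\Im f)=0$, and therefore $\Im f$ and $A/B$ lie in $\mathcal S$. By minimality $f=0$.

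(ii) Next we enlarge $A_0$ as far as possible.

Consider the lattices $B\supset A_0$ with $B/A_0\in\mathcal S$ and $\Hom(B/tB,N)=0$. None of them contains $t^{-1}A$, since $t^{-1}A/A_0$ is an extension of $G_x$ by $A/A_0$ and so lies in $\W_\theta\setminus\mathcal S$. So they are all contained in $t^{-c}A$, and there is a maximal one $B$. By \eqref{e:add} and Proposition \ref{p:negativity}(b),
\[\chi(N,B)=\chi(N,A_0)=\chi(N,A)<0.\]
Hence Lemma \ref{l:lattice}(b) gives a non-zero map $g\colon N\to t^{-1}B/B$.

(iii) Finally we show that $g$ is injective.

Write $\Im g=B'/B$ for a lattice $B'$. We have $\theta(B'/A_0)=\theta(\Im g)\ge0$. On the other hand $B'/A_0$ is a submodule of $t^{-c-1}A/A_0\in\W_\theta$, so $\theta(B'/A_0)\le0$. Hence $\Im g$ and $B'/A_0$ lie in $\mathcal S$. By maximality of $B$ there is a non-zero map $h\colon B'\to N$ vanishing on $tB'$. Its restriction to $B$ vanishes on $tB$, so this restriction is zero. Thus $h$ induces a non-zero map $B'/B\to N$. The composition $N\to B'/B\to N$ is non-zero, hence invertible, and so $g$ is injective.

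The module $t^{-1}B/B$ has dimension vector $\delta$. Since $\delta$ is central and $N$ is not, $g$ is not surjective.
\end{proof}

\section{Jacobian algebras associated with dimer models}\label{s:dimer}

In this section we treat the toric case, and then extend the result by mutation.

\subsection{Summands of rank one}
Let $(Q,W)$ be the QP of a consistent dimer model on a torus, without bivalent nodes. The algebra $\Lambda=\CC Q/\langle\partial_aW\rangle$ satisfies (N1) and (N2), where $R$ is the associated toric ring and all $M_i$ have rank one \cite{bro,iu}. There is a grading of $\Lambda$ in which all arrows have positive degree, so (N3) holds for the irrelevant ideal $\m$, and $\fl\Lambda=\fl\P(Q,W)$.

\begin{theorem}\label{t:toric}
Let $\Lambda$ satisfy {\rm(N1)--(N3)} with $\delta=(1,\dots,1)$. Then every attractor brick is simple or central.
\end{theorem}

\begin{proof}
Let $N$ be a non-central attractor brick, and put $\theta=\theta_N$. By Theorem \ref{t:bound} we have $\dimv N<\delta$, so each $e_iN$ has dimension at most one. Let $H$ be the set of pairs $(i,j)$ with $i\neq j$ and $e_j\Lambda e_iN\neq0$, and put
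\[\eta(d)=\sum_{(i,j)\in H}(d_i-d_j).\]
Then $\eta(\delta)=0=\eta(N)$. For a submodule $L\subset N$, the number $-\eta(L)$ counts the pairs $(i,j)\in H$ with $e_iL=0\neq e_jL$. Since $N$ is indecomposable, it follows that $N$ is $\eta$-stable. Hence $N$ is stable for $\theta'=\theta+\epsilon\eta$ for every rational $\epsilon>0$.

Take $\epsilon$ small. Then take a $\delta$-generic form $\theta''$ very close to $\theta'$ with $\theta''(N)<0$, which is possible because $\dimv N$ is not proportional to $\delta$. Let $(X,\T)$ be a model with $\theta''$-stable point modules. They are $\theta'$-semistable and $\theta$-semistable, so the model is adapted to $N$.

Let $x\in F$. By Proposition \ref{p:negativity}(b) and Lemma \ref{l:lattice}(b), there is a non-zero map $G_x\to N$ or $N\to G_x$. Since $N$ is simple in $\W_{\theta'}$, a map of the first kind is surjective and a map of the second kind is injective. The first kind is excluded by $\theta''(N)<0$. Thus $N$ is a submodule of $G_x$ for \emph{every} $x\in F$.

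Suppose that $N$ is not simple. Then there are $i\neq j$ and $a\in e_j\Lambda e_i$ with $aN\neq0$. The map of line bundles $a\colon\T_i\to\T_j$ vanishes at no point of $F$, so it is an isomorphism near $F$. Hence $a\colon e_i\Psi\G\to e_j\Psi\G$ is a quasi-isomorphism for every complex $\G$ supported on $F$. This fails for $\G=\Phi S_i$.
\end{proof}

\subsection{Mutation}
The following is a version for modules of the mutation invariance studied in \cite{mou}.

\begin{proposition}\label{p:mutation}
Let $(Q,W)$ be a reduced QP without loops, and $k$ a vertex not lying on a 2-cycle. Then $\P(Q,W)$ has an attractor brick which is neither simple nor central if and only if $\P(\mu_k(Q,W))$ has one.
\end{proposition}

\begin{proof}
Since mutation is an involution, one implication suffices. By \cite{ky}, the category $\mathcal A=\fl\P(Q,W)$ is the heart of a bounded t-structure on a 3-CY triangulated category with Euler form $\chi$. Both tilts of $\mathcal A$ at $S_k$ are equivalent to $\fl\P(\mu_k(Q,W))$, compatibly with $\chi$.

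Let $N\in\mathcal A$ be a non-simple, non-central attractor brick, and put $\theta=\theta_N$. If $S_k$ is a submodule of $N$ then $\theta(S_k)\le0$, and if it is a factor module then $\theta(S_k)\ge0$. It cannot be both, since $N$ is a non-simple brick. So up to duality we may assume that $\Hom(S_k,N)=0$ and $\theta(S_k)\ge0$.

Let $\mathcal A'$ be the tilt consisting of the objects $L$ with $\Hom(S_k,H^0L)=0$, $H^1L\in\add S_k$ and no other cohomology. Then $N$ is a non-central brick in $\mathcal A'$. For a subobject $L$ of $N$ in $\mathcal A'$, the map $H^0L\to N$ is injective, so
\[\theta(L)=\theta(H^0L)-\theta(H^1L)\le0.\]
Thus $N$ is an attractor brick in $\mathcal A'$.

The simple objects of $\mathcal A'$ are $S_k[-1]$ and the universal extensions
\[0\to S_j\to S'_j\to S_k^b\to0,\qquad b=\ext^1(S_k,S_j),\quad j\neq k.\]
Suppose $N\simeq S_j'$. Since $k$ lies on no 2-cycle, we get $\theta(S_j)=b\,\chi(S_j,S_k)=b^2$. This forces $b=0$ and $N\simeq S_j$, a contradiction. So $N$ is not simple in $\mathcal A'$.
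\end{proof}

By \cite[Theorem 5.1]{birs}, the mutations of a dimer QP describe the 3-CY algebras obtained by mutation of tilting modules. These have summands of higher rank in general, so the next result goes beyond Theorem \ref{t:toric}.

\begin{cor}\label{c:mutation}
Let $(Q,W)$ be obtained by a sequence of mutations from the QP of a consistent dimer model without loops. Then every attractor brick over $\P(Q,W)$ is simple or central.
\end{cor}

\section{Jacobian algebras associated with helices}\label{s:helix}

For helices the ranks $r_i$ can be arbitrarily large. On the other hand we can write down enough models explicitly.

\subsection{Helices and their models}
Let $Z$ be a smooth del Pezzo surface with canonical bundle $\omega$. For a sheaf $\G$ on $Z$ put $\deg\G=-c_1(\omega)\cdot c_1(\G)$. A \emph{geometric helix} is a sequence $(E_i)_{i\in\ZZ}$ of vector bundles such that $E_{i-n}=E_i\otimes\omega$, any $n$ consecutive members (a \emph{thread}) form a full exceptional collection, and $\Ext^k(E_i,E_j)=0$ for $k>0$ and $i<j$. Put $r_i=\rk E_i$ and $\nu_i=\deg E_i/r_i$.

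Let $p\colon X\to Z$ be the total space of $\omega$, and put
\[R=\bigoplus_{k\ge0}H^0(Z,\omega^{-k}),\qquad \T=\bigoplus_{i=1}^np^*E_i^\vee,\qquad\Lambda=\End_X(\T).\]
By \cite{bs,vdb}, the algebra $\Lambda$ is given by a QP, it satisfies (N1)--(N3) for the irrelevant ideal, and $(X,\T)$ is a model. The fibre $F$ is the zero section $Z$. Since $p^*\omega$ is trivial outside $Z$, the algebra $\Lambda=\End(\T|_{X\setminus Z})$ does not depend on the thread. So each thread gives a model of the same algebra. We number the simple modules periodically, so that $S_0=S_n$.

We regard sheaves on $Z$ as sheaves on $X$. Then $\Psi$ identifies $K_0(Z)$ with $K_0(\fl\Lambda)$, and Riemann-Roch gives
\begin{equation}\label{e:rr}
\chi(\Psi\G,\Psi\G')=\chi_Z(\G,\G')-\chi_Z(\G',\G)=\rk\G\deg\G'-\rk\G'\deg\G.
\end{equation}
For a vector bundle $\G$ on $Z$, the derived dual on $X$ is a bundle on $Z$ of the same rank, placed in degree one. So if the class of $N\in\fl\Lambda$ has rank $m$ in $K_0(Z)$, then
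\begin{equation}\label{e:delta}
\Delta_N=mZ.
\end{equation}

We need the following standard facts. Each $E_i$ is slope stable with respect to $\omega^{-1}$, since its restriction to a smooth anticanonical curve is simple and hence stable (see \cite{ko}). For $i<j<i+n$, formula \eqref{e:rr} gives $\hom(E_i,E_j)=r_ir_j(\nu_j-\nu_i)$. So the slopes $\nu_i$ are non-decreasing, and members of the helix with the same slope are orthogonal. Permuting such members, periodically in $i$, gives another geometric helix with the same algebra $\Lambda$. Computing $\RHom_Z(E_i,-)$ for $1\le i\le n$, and using Serre duality for the second formula, we get
\begin{equation}\label{e:simples}
\begin{aligned}
\Psi(E_j)&=S_j&&\text{if }j\ge1\text{ and }\nu_j=\nu_1,\\
\Psi(E_j[2])&=S_j&&\text{if }j\le0\text{ and }\nu_j=\nu_0.
\end{aligned}
\end{equation}
In particular $\Ext^1_\Lambda(S_1,S_1)=\Ext^1_Z(E_1,E_1)\oplus\Hom_Z(E_1,E_1\otimes\omega)=0$. Varying the thread, we get $\Ext^1_\Lambda(S_j,S_j)=0$ for all $j$.

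Let $\Pi$ be the quotient of $\RR^n$ by the radical of $\chi$, and let $v_j\in\Pi$ be the class of $S_j$. By \eqref{e:rr}, $\Pi$ is a plane oriented by $\chi$, and each thread gives it coordinates $(\rk,\deg)$.

\begin{lemma}\label{l:fan}
The cones $\RR_{\ge0}v_j+\RR_{\ge0}v_{j+1}$ cover $\Pi$. We have $v_{j+1}\in\RR_{>0}v_j$ if and only if $\nu_j=\nu_{j+1}$.
\end{lemma}

\begin{proof}
In the coordinates of the thread starting with $E_{j+1}$, we have $v_j=r_j(1,\nu_j)$ and $v_{j+1}=r_{j+1}(1,\nu_{j+1})$ by \eqref{e:simples}. So the oriented angle from $v_j$ to $v_{j+1}$ lies in $[0,\pi)$, and it is zero exactly when $\nu_j=\nu_{j+1}$. These angles are not all zero, since $\nu_0<\nu_n$. As $v_n=v_0$, the sequence winds around the origin at least once.
\end{proof}

\subsection{Semistable modules}
In the next two lemmas we use the thread $E_1,\dots,E_n$ and fix
\[0\neq v\in\RR_{\ge0}v_0+\RR_{\ge0}v_1,\qquad\theta=\chi(-,v).\]
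Then $v=m(1,\nu)$ with $m>0$ and $\nu_0\le\nu\le\nu_1$. For a sheaf $\G$ on $Z$ we have
\begin{equation}\label{e:theta}
\theta(\Psi\G)=m(\nu\rk\G-\deg\G).
\end{equation}

\begin{lemma}\label{l:points}
The module $G_x$ is $\theta$-semistable for all $x$ in a dense open subset of $Z$.
\end{lemma}

\begin{proof}
Choose $0\neq f\in H^0(Z,\omega^{-1})\subset\m$, and let $f(x)\neq0$. The fibre $p^{-1}(x)$ gives an arc through $x$, transversal to $Z$, along which we may take $t=f$.

Let $B$ be a lattice and $k\in\{0,1\}$. We claim that $\chi(S_k,B)\ge-r_k$. Let $\mathfrak a\subset\Lambda$ be the annihilator of $S_k$, and consider the lattices
\[B^-=\mathfrak aB,\qquad B^+=\{b\in V\mid\mathfrak ab\subset B\}.\]
We have $\ext^1(S_k,B)=\hom(S_k,V/B)=\dim B^+/B$, and $\ext^3(S_k,B)=\dim B/B^-$ by \eqref{e:cy}. So $\chi(S_k,B)\ge-\dim B^+/B^-$. Since $\Ext^1(S_k,S_k)=0$, the module $B^+/B^-$ is a direct sum of copies of $S_k$, and it is annihilated by $f$. Hence it is a factor module of $B^+/tB^+$, in which $S_k$ has multiplicity $r_k$. This proves the claim.

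By \eqref{e:simples}, \eqref{e:delta} and Lemma \ref{l:divisor}(a), we have $\chi(S_k,tA)=\chi(S_k,A)=-r_k$. A submodule $L\subset G_x$ has the form $B/tA$ for a lattice $B$. By \eqref{e:add} and the claim, $\chi(S_k,L)\ge0$ for $k=0,1$. Thus $\theta(L)\le0$.
\end{proof}

For $N\in\fl\Lambda$, consider the closed subsets
\[Z^+=\{x\in Z\mid\Hom(N,G_x)\neq0\},\qquad Z^-=\{x\in Z\mid\Hom(G_x,N)\neq0\}.\]

\begin{lemma}\label{l:support}
Let $N\in\fl\Lambda$ be $\theta$-semistable.
\begin{itemize}
\item[(a)] If $v\notin\RR_{>0}v_1$, then $Z^+$ is finite. If $Z^+=Z$, then $N$ has a factor module $S_j$ with $j\ge1$ and $\nu_j=\nu_1$.
\item[(b)] If $v\notin\RR_{>0}v_0$, then $Z^-$ is finite. If $Z^-=Z$, then $N$ has a submodule $S_j$ with $j\le0$ and $\nu_j=\nu_0$.
\end{itemize}
\end{lemma}

\begin{proof}
The thread $E_n^\vee,\dots,E_1^\vee$ of the dual helix gives a model of $\Lambda^{\rm op}$ with point modules $G_x^*$. So (b) is (a) for $N^*$, and we only prove (a).

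(i) We show that $\theta(H^2(X,\T\otimes\G))\ge0$ for every coherent sheaf $\G$ on $X$ supported on $Z$.

If $\G$ is an $\OO_Z$-module, then $H^2(X,\T\otimes\G)$ is dual to $\Hom_Z(\G,\T^\vee|_Z\otimes\omega)$. Evaluation at finitely many general points embeds the latter in a direct sum of modules $G_x^*$. By Lemma \ref{l:points}, $\theta$ is therefore non-negative on all factor modules of $H^2(X,\T\otimes\G)$. In general, filter $\G$ by $\OO_Z$-modules and use that $H^2$ is right exact on sheaves supported on $Z$.

(ii) The complex $\Phi N$ has no cohomology in positive degrees. Let $\E$ and $\E'$ be its cohomology sheaves in degrees $0$ and $-1$. We show that $\theta(\Psi\E)\ge0$.

The complex $\Psi(\tau_{<0}\Phi N)$ has no cohomology above degree one, and in degree one it has $H^2(X,\T\otimes\E')$. The triangle $\tau_{<0}\Phi N\to\Phi N\to\E\to$ now shows that $\Psi\E$ is a module, and gives an exact sequence
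\[N\to\Psi\E\to H^2(X,\T\otimes\E')\to0.\]
The assertion follows from (i) and the semistability of $N$.

(iii) Let $\mathcal I$ be the ideal sheaf of $Z$, and put $\E_k=\mathcal I^k\E/\mathcal I^{k+1}\E$. We show that $\deg\E_0=\nu\rk\E_0$.

The sheaf $\E=\T^\vee\otimes_\Lambda N$ is a quotient of a direct sum of copies of $\T^\vee$. So $\E_k$ is a quotient of a direct sum of bundles $E_i\otimes\omega^{-k}$ with $1\le i\le n$, and these are stable of slope at least $\nu_1$. Torsion sheaves have non-negative degree, so
\begin{equation}\label{e:slope}
\deg\E_k\ge\nu_1\rk\E_k\ge\nu\rk\E_k.
\end{equation}
By \eqref{e:theta} we have $\theta(\Psi\E_k)\le0$ for all $k$, and by (ii) equality holds.

(iv) Since $\Hom(N,G_x)=\Hom(\E,\OO_x)$, the set $Z^+$ is the support of $\E_0$. If $v\notin\RR_{>0}v_1$, then $\nu<\nu_1$. By (iii) and \eqref{e:slope}, the sheaf $\E_0$ then has rank and degree zero, so its support is finite.

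If $Z^+=Z$, then $\E_0$ has positive rank. By (iii) it has a stable torsion-free quotient $\G$ of slope at most $\nu$. There is a non-zero map $E_j\to\G$ for some $1\le j\le n$. By stability it is injective, both sheaves have the same rank and slope, and $\nu_j=\nu_1=\nu$. The determinant of $E_j\to\G^{\vee\vee}$ vanishes on an effective divisor of degree zero, so this map is an isomorphism. We obtain a non-zero map $\E\to E_j$. By \eqref{e:simples},
\[\Hom(N,S_j)=\Hom(\Phi N,E_j)=\Hom(\E,E_j)\neq0.\qedhere\]
\end{proof}

\subsection{Main results for helices}
It remains to choose the thread according to the module.

\begin{theorem}\label{t:helix}
Let $\Lambda$ be the algebra of a geometric helix on a del Pezzo surface. Then every attractor brick is simple or central.
\end{theorem}

\begin{proof}
Let $N$ be an attractor brick whose class $v\in\Pi$ is non-zero. Suppose that the helix is numbered so that $v\in\RR_{\ge0}v_0+\RR_{\ge0}v_1$. Then the class of $N$ has positive rank, so $\chi(N,\gamma^*\T)<0$ for every arc $\gamma$ by \eqref{e:delta} and Lemma \ref{l:divisor}(a). Lemma \ref{l:lattice}(b) gives $Z=Z^+\cup Z^-$, and hence
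\begin{equation}\label{e:either}
Z^+=Z\quad\text{or}\quad Z^-=Z.
\end{equation}
Such a numbering exists by Lemma \ref{l:fan}. By Lemma \ref{l:support}, it follows that $v\in\RR_{>0}v_i$ for some $i$.

Let $J=\{j\in\ZZ\mid\nu_j=\nu_i\}$. This is an interval, and $v_j\in\RR_{>0}v$ for all $j\in J$. We permute the members of the helix indexed by $J$ and shift the numbering, so that $J$ contains $0$ or $1$, and so that for $j\in J$
\begin{equation}\label{e:cut}
S_j\text{ is a factor module of }N\iff j\le0.
\end{equation}
Then $v\in\RR_{\ge0}v_0+\RR_{\ge0}v_1$, so \eqref{e:either} holds for the new thread. Note that for $k\in\{0,1\}$ we have $k\in J$ if and only if $v\in\RR_{>0}v_k$, by Lemma \ref{l:fan}.

If $Z^+=Z$, then Lemma \ref{l:support}(a) shows that $1\in J$ and that $N$ has a factor module $S_j$ with $j\in J$ and $j\ge1$. This contradicts \eqref{e:cut}. So $Z^-=Z$. By Lemma \ref{l:support}(b), we have $0\in J$, and $N$ has a submodule $S_j$ with $j\in J$ and $j\le0$. By \eqref{e:cut}, $S_j$ is also a factor module of $N$. Since $N$ is a brick, $N\simeq S_j$.
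\end{proof}

The same lemmas also control the central classes.

\begin{proposition}\label{p:central}
Let $\Lambda$ be as in Theorem \ref{t:helix}. There is a linear form $\theta$ vanishing on all central vectors, such that every finite dimensional $\theta$-semistable $\Lambda$-module with central dimension vector has dimension vector in $\ZZ\delta$.
\end{proposition}

\begin{proof}
Number the helix so that $\nu_0<\nu_1$, and put $\theta=\chi(-,v_0+v_1)$. Let $N$ be $\theta$-semistable with central dimension vector. Since $\pi$ is an isomorphism away from $\m$, the summands of $N$ supported at other points have dimension vectors in $\ZZ\delta$. So we may assume $N\in\fl\Lambda$.

By Lemma \ref{l:support}, the set $Z^+\cup Z^-$ is finite, and by \eqref{e:delta} we have $\Delta_N=0$. For $x\in Z$ outside this finite set, Lemmas \ref{l:divisor}(a) and \ref{l:lattice}(b) give $\Ext^k(N,G_x)=0$ for all $k$. So $\Phi N$ has finite support, and $\dimv N\in\ZZ\delta$.
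\end{proof}

\section{Donaldson-Thomas invariants are determined by the quiver}\label{s:dt}

In this section we deduce the attractor conjecture. Let $(Q,W)$ be a QP with polynomial potential, and put $\Lambda=\CC Q/\langle\partial_aW\rangle$. Let $d\neq0$ be a dimension vector. A linear form $\theta$ with $\theta(d)=0$ is \emph{generic for $d$} if it vanishes on no $d'$ with $0<d'<d$ which is not proportional to $d$. For such $\theta$ one has the refined DT invariant $\Omega_\theta(d)$. Its rational version $\bar\Omega_\theta(d)$ is a universal combination of the $\Omega_\theta(d/k)$, and conversely. The attractor invariant $\Omega_*(d)$ is $\Omega_\theta(d)$ for a generic $\theta$ sufficiently close to $\chi(-,d)$. We refer to \cite{dm,mp} for the definitions, and use only the following properties.

\begin{itemize}
\item[(D1)] If there is no $\theta$-semistable $\Lambda$-module of dimension vector $d$, then $\Omega_\theta(d)=0=\bar\Omega_\theta(d)$. If $Q$ has no loop at $i$, then $\Omega_\theta(\varepsilon_i)=1$ and $\Omega_\theta(k\varepsilon_i)=0$ for $k\ge2$.
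\item[(D2)] (Flow tree formula \cite{ab}.) The invariant $\bar\Omega_\theta(d)$ equals $\bar\Omega_*(d)$ plus a linear combination of the products $\bar\Omega_*(d_1)\cdots\bar\Omega_*(d_s)$ with $d=d_1+\cdots+d_s$ and $s\ge2$. The coefficients depend only on $\chi$, $\theta$ and the $d_l$. They are sums over binary trees, in which a splitting into $d'$ and $d''$ contributes a factor which vanishes if $\chi(d',d'')=0$. In particular a coefficient is zero if $d$ or some $d_l$ is central.
\end{itemize}

\begin{theorem}\label{t:dt}
Let $(Q,W)$ be the QP of a consistent dimer model, or of a geometric helix on a del Pezzo surface.
\begin{itemize}
\item[(a)] If $d$ is not central, then $\Omega_*(d)=1$ if $d=\varepsilon_i$ for some $i$, and $\Omega_*(d)=0$ otherwise.
\item[(b)] If $d$ is not central and $\theta$ is generic for $d$, then $\Omega_\theta(d)$ depends only on $d$, $\theta$ and the exchange matrix of $Q$.
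\item[(c)] In the case of a helix, $\Omega_*(d)=0$ also for every central $d\notin\ZZ\delta$.
\end{itemize}
\end{theorem}

\begin{proof}
In both cases $\Lambda$ has a grading with arrows of positive degree, so each $S_i$ has a finite resolution by direct sums of modules $\Lambda e_j$. Hence $\chi(\varepsilon_i,\dimv N)=\sum_k(-1)^k\ext^k(S_i,N)$ for every finite dimensional module $N$. In particular, a module supported away from $\m$ has central dimension vector.

(a) Let $\theta$ be generic for $d$ and close to $\chi(-,d)$, and suppose that there is a $\theta$-semistable module of dimension vector $d$. Let $N$ be one of its stable factors. Then $\dimv N$ is a positive multiple of $d$, so it is not central. Being a brick, $N$ is supported at a single point, which must be $\m$. Since $\theta$ is close to $\chi(-,d)$, the module $N$ is an attractor brick. It is simple by Theorem \ref{t:toric} or Theorem \ref{t:helix}. So by (D1) we have $\Omega_*(d)=0$ unless $d$ is a multiple of some $\varepsilon_i$.

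It remains to see that there is no loop at $i$ when $\varepsilon_i$ is not central. For helices this was noted after \eqref{e:simples}. For a dimer model, each relation $\partial_aW$ is a difference of two paths of length at least two without repeated arrows. So a loop at $i$ gives a module of dimension vector $\varepsilon_i$, on which this loop acts as $1$ and all other arrows act as $0$. This module is supported away from $\m$, so $\varepsilon_i$ is central.

(b) This follows from (a) and (D2).

(c) Let $\theta$ be generic for $d$ and close to the form in Proposition \ref{p:central}. There is no $\theta$-semistable module of dimension vector $d$, so $\bar\Omega_*(d)=\bar\Omega_\theta(d)=0$ by (D2) and (D1). The same applies to each integral vector $d/k$. Hence $\Omega_*(d)=0$.
\end{proof}

\end{document}
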